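\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\JJ}{\mathscr J}
\newcommand{\LL}{\mathscr L}
\newcommand{\MM}{\mathsf M}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hur}{H_{\mathrm{nr}}}
\newcommand{\Hred}{\overline{H}}
\newcommand{\wt}{\widetilde}
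\newcommand{\bslash}{\smallsetminus}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Universal unramified cohomology in higher degrees]{Universal unramified cohomology of cubics and complete intersections in higher degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $i\geq 3$. We show that the degree $i$ unramified cohomology of any smooth complex cubic hypersurface of dimension at least $2^{i-1}$ is finite, and that only constant classes are added to it when the ground field is extended. The first case is the universal triviality of the third unramified cohomology of cubic fourfolds. We also prove universal triviality in degree $i$ for every smooth complete intersection of multidegree $(d_1,\dots,d_c)$ in $\P^N$ with $N\geq 8\sum d_a^{i-1}$. The proofs rely on norm varieties and on degree formulas in Morava $K$-theory.
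\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective connected variety over $\C$. The group $\Hur^i(X/\C,\Q/\Z(i-1))$ is called \textsl{universally trivial} if
$$
H^i(F,\Q/\Z(i-1)) \to \Hur^i(X_F/F,\Q/\Z(i-1))
$$
is bijective for all fields $F\supset\C$. This holds in every degree when $X$ is stably rational. Auel, Colliot-Th\'el\`ene, and Parimala \cite[\S2]{ACP} raised the following problem.

\begin{question}
Is the unramified cohomology of a smooth complex cubic hypersurface of dimension at least $2$ universally trivial in every degree?
\end{question}

There are two things to decide: whether the group vanishes over $\C$, and whether new classes can appear over larger fields. For cubic fourfolds and $i=3$, the vanishing over $\C$ follows from \cite[Thm.~18]{voisin:aspects} and \cite[Thm.~1.1]{CTV}. The main theorem of \cite{ACP} is that no new classes appear if the fourfold is very general among those containing a plane. Voisin \cite{voisin:unirational} extended this to all smooth cubic fourfolds, and Colliot-Th\'el\`ene \cite[Thm.~5.6]{CT:descente} proved universal triviality in degree $3$ for smooth Fano hypersurfaces of dimension at least $5$. These extensions rest on the link between $\Hur^3$ and cycles of codimension $2$.

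Much less is in the literature for $i\geq4$. Certain special cubics have universally trivial $\CH_0$, and hence universally trivial unramified cohomology, see \cite{voisin:cubic}, \cite{CT:diagonales}, \cite{TZ}. This cannot be the general explanation, since $\CH_0$ of a very general cubic threefold is not universally trivial \cite{EGFS}. For cubic fivefolds, Fu and Tian \cite{FT} prove the vanishing over $\C$ in all positive degrees, and leave open what happens over larger fields.

Our first result extends the theorem of \cite{ACP} to every cohomological degree, with no generality assumption on the cubic.

\begin{theoremintro}
\label{thm:cubic}
Let $i\geq3$ and let $X$ be a smooth complex cubic hypersurface of dimension $n\geq 2^{i-1}$. Then $\Hur^i(X/\C,\Q/\Z(i-1))$ is finite, and for every field extension $F/\C$ the map
$$
H^i(F,\Q/\Z(i-1))\oplus \Hur^i(X/\C,\Q/\Z(i-1)) \to \Hur^i(X_F/F,\Q/\Z(i-1))
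$$
is an isomorphism. In degrees less than $i$, the unramified cohomology of $X$ is universally trivial.
\end{theoremintro}

In this range, vanishing over $\C$ therefore implies universal triviality. For $(i,n)=(3,4)$ we recover the theorems of \cite{ACP} and \cite{voisin:unirational} on cubic fourfolds. The next boundary cases are degree $4$ on cubic eightfolds and degree $5$ in dimension $16$. Our second result gives universal triviality outright, for equations of any degree.

\begin{theoremintro}
\label{thm:ci}
Let $i\geq3$ and let $X\subset\P^N$ be a smooth complex complete intersection of multidegree $(d_1,\dots,d_c)$, with all $d_a\geq2$. If $N\geq 8\sum_a d_a^{\,i-1}$, then $\Hur^i(X/\C,\Q/\Z(i-1))$ is universally trivial.
\end{theoremintro}

Sharper bounds are given in Theorem~\ref{thm:ci_text}. We do not settle the Question. Our method does not compute the finite group in Theorem~\ref{thm:cubic}, and it does not reach degree $4$ on cubic fourfolds.

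Here is the strategy. Modulo constants, an unramified class with $\Z/p$ coefficients dies over any field where the generic point of $X$ becomes rationally equivalent, modulo $p$, to a complex point. We construct a smooth projective variety $V$ whose function field has this property and whose Morava genus of height $i-1$ is nonzero. We then show that such a variety can kill only boundedly many Galois cohomology classes of degree $i$, over any extension of its ground field.

Several ingredients are borrowed. The reduction from arbitrary classes to symbols, through a tower of norm varieties, is due to Orlov, Vishik, and Voevodsky \cite{OVV}. Degree formulas go back to Rost and to Levine--Morel \cite{LM}. The principle that Morava $K$-theory of height $j$ governs cohomological invariants of degree at most $j+1$ is developed in \cite{SS} and \cite{LS}. Proposition~\ref{prop:kernel} is an instance of it, and is closest to the results of Lavrenov and Sechin \cite{LS}. Weil restriction enters our construction for cubics much as symmetric powers enter Rost's construction of norm varieties \cite{SJ}. Lines of high contact and chains of lines are classical tools for $0$-cycles, cf.\ \cite{roitman} and \cite{kollar}.

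In \S\ref{sec:unramified}, we reduce both theorems to bounds on the kernels of restriction maps in Galois cohomology. These bounds are established in \S\ref{sec:kernel}. The variety $V$ is constructed for complete intersections in \S\ref{sec:chains}, and for cubics, where a different idea is needed to reach dimension $2^{i-1}$, in \S\ref{sec:cubics}. The proofs are assembled in \S\ref{sec:proof}.

\section{Unramified cohomology and 0-cycles}
\label{sec:unramified}

\subsection{Normalized classes}
Over fields containing $\C$ we drop Tate twists. Let $X$ be a smooth projective connected complex variety with a base point $x_0\in X(\C)$. Let $i\geq1$, and let $\Lambda$ be $\Q/\Z$ or $\Z/p$, with $p$ prime. The group $\Hur^i(X_F/F,\Lambda)$ consists of the classes in $H^i(F(X),\Lambda)$ with trivial residue along every prime divisor of $X_F$, see \cite{CT:barbara}. Unramified classes can be evaluated at points. For $L\supset F$ this gives a pairing
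$$
\Hur^i(X_F/F,\Lambda)\times \CH_0(X_L)\to H^i(L,\Lambda),
$$
compatible with extensions of $L$, see \cite[\S2]{merkurjev}. Let $\eta\in X(\C(X))$ be the generic point. For $L=F(X)$, the value $\xi(\eta)$ is $\xi$ itself.

Write $\Hred^i(X_F,\Lambda)$ for the subgroup of classes vanishing at $x_0$, so that
$$
\Hur^i(X_F/F,\Lambda)=H^i(F,\Lambda)\oplus\Hred^i(X_F,\Lambda).
$$

\begin{lemma}
\label{lem:torsion}
The $p$-torsion subgroup of $\Hred^i(X_F,\Q/\Z)$ is $\Hred^i(X_F,\Z/p)$. If $X$ is Fano, then $\Hred^i(X_F,\Q/\Z)$ is killed by a positive integer independent of $F$. For a cubic hypersurface of dimension at least $2$, it is killed by $2$.
\end{lemma}
\begin{proof}
By the norm residue theorem \cite{voevodsky}, $H^r(L,\Z/p)$ is the $p$-torsion subgroup of $H^r(L,\Q/\Z)$ for all $r$ and all $L\supset\C$. Applying this to $F$, to $F(X)$, and to the function fields of divisors gives the first claim. If $X$ is Fano, then $\eta-x_0$ is a torsion element of $\CH_0(X_{\C(X)})$ by \cite[Prop.~11]{CT:finitude}. For a cubic it is killed by $2$, by \cite[Prop.~2.1]{ACP}. The other claims follow, because $\xi=\xi(\eta-x_0)$ for $\xi\in\Hred^i$.
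\end{proof}

For a smooth projective variety $V$ over a field $k$, not necessarily connected, let $N^i(V)\subset H^i(k,\Z/p)$ be the group of classes that die in the function field of every component of $V$.

\begin{lemma}
\label{lem:embed}
Let $k=\C(X)(t_1,\dots,t_r)$ and $k_F=F(X)(t_1,\dots,t_r)$, with $r\geq0$ indeterminates. Let $V$ be a smooth projective $k$-variety such that $\eta-x_0\in p\,\CH_0(X_L)$ whenever $L$ is the function field of a component of $V$. Then $\Hred^i(X_F,\Z/p)$ embeds in $N^i(V_{k_F})$.
\end{lemma}
\begin{proof}
The map $H^i(F(X),\Z/p)\to H^i(k_F,\Z/p)$ is injective. The function field $L'$ of a component of $V_{k_F}$ contains that of a component of $V$. Hence the image $\xi(\eta-x_0)$ of $\xi\in\Hred^i(X_F,\Z/p)$ in $H^i(L',\Z/p)$ is zero.
\end{proof}

\subsection{Boundedness implies rigidity}

\begin{lemma}
\label{lem:rigid}
Suppose that the groups $\Hred^i(X_F,\Lambda)$ are finite, of order bounded independently of $F$. Then $\Hred^i(X,\Lambda)\to\Hred^i(X_F,\Lambda)$ is bijective for every $F/\C$.
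\end{lemma}
\begin{proof}
For an integral complex variety $Y$, the map $H^*(\C(Y),\Lambda)\to H^*(F(Y),\Lambda)$ is injective, as one sees by spreading out and specializing. This gives injectivity. Applied to divisors of $X$, it also shows that a class over $\C(X)$ which becomes unramified on $X_F$ is unramified on $X$.

It remains to see that any $\xi\in\Hred^i(X_F,\Lambda)$ comes from $H^i(\C(X),\Lambda)$. By a limit argument, we may take $F=\C(W)$ for an integral variety $W$. Extend $\xi$ to an \'etale cohomology class on a dense open subset of $X\times W$. The projections $W^r\to W$ produce $r$ elements of $\Hred^i(X_{\C(W^r)},\Lambda)$. For large $r$, two of them coincide, say the first two. They then agree on a dense open subset of $X\times W^r$. Restrict this equality to $X\times W\times\{(w_2,\dots,w_r)\}$ for a general complex point $(w_2,\dots,w_r)$. It says that $\xi$ is the pull-back of its own restriction to the generic point of $X\times\{w_2\}$.
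\end{proof}

\section{Galois cohomology and the Morava genus}
\label{sec:kernel}

In this section, $k$ is a field of characteristic zero containing the $p$th roots of unity. We fix $j\geq1$ and put $b=p^j-1$.

\subsection{A degree formula}
The formal group law with logarithm $\sum_{r\geq0}x^{p^{jr}}/p^r$ is defined over $\Z_{(p)}$. Its reduction modulo $p$ is Honda's law of height $j$, for which $[p](x)=x^{p^j}$. It is classified by a ring homomorphism $\chi:\mathbb L\to\F_p$ on the Lazard ring, the \textsl{Morava genus of height $j$}. The logarithm is $x$ times a power series in $x^b$. Hence, for $Y$ smooth, projective, and connected,
\begin{equation}
\label{eq:sparse}
\chi(Y)=0 \quad\text{unless } b \text{ divides } \dim Y.
\end{equation}
In dimension zero, $\chi$ is the degree modulo $p$.

For a quasi-projective $k$-scheme $Y$, put $\MM(Y)=\Omega_*(Y)\otimes_{\mathbb L}\F_p$, where $\Omega_*$ is algebraic cobordism. This is algebraic Morava $K$-theory with the grading forgotten. We use the following facts from \cite{LM}.
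\begin{itemize}
\item The group $\MM(Y)$ is generated by classes $[Y'\to Y]$ of projective morphisms with $Y'$ smooth. For $Z\subset Y$ closed, $\MM(Z)\to\MM(Y)\to\MM(Y\bslash Z)\to0$ is exact. For $Y$ projective, push-forward gives $\int_Y:\MM(Y)\to\F_p$, sending $[Y'\to Y]$ to $\chi(Y')$.
\item On smooth varieties, $\MM$ is an oriented cohomology theory with the above formal group law. In particular, $\MM(\P^r)=\F_p[h]/(h^{r+1})$ with $h=c_1(\OO(1))$ and $\int h^r=1$. The top Chern class $e(\EE)$ of a vector bundle is the class of the zero scheme of any transverse section.
\item For $Y$ smooth and connected, restriction to the generic point is a ring homomorphism $\rk:\MM(Y)\to\F_p$. Its kernel is spanned by the classes of resolutions of proper closed subvarieties \cite[Thm.~4.4.7]{LM}. Classes coming from $\Omega^{>0}(Y)$ are nilpotent, since $\Omega^r(Y)=0$ for $r>\dim Y$. So classes of nonzero rank are invertible.
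\end{itemize}

\begin{lemma}
\label{lem:degree}
Let $R$ be a smooth projective connected $k$-variety of dimension at most $b$, all of whose closed points have degree divisible by $p$. Let $V$ be a smooth projective $k$-variety such that $R$ acquires a closed point of degree prime to $p$ over the function field of each component of $V$.
\begin{enumerate}
\item If $\chi(R)=0$, for instance if $\dim R<b$, then $\int_V$ vanishes on $\MM(V)$.
\item If $\dim R=b$ and $R(k')\neq\emptyset$ for an extension $k'/k$, then there is a nilpotent element $\alpha\in\MM(V_{k'})$ such that
$$
\int_{V_{k'}}\gamma\,(1-\alpha)=0\qquad\text{for all }\gamma\in\MM(V).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Resolutions of proper subvarieties of $R$ have genus zero, by \eqref{eq:sparse} and the assumption on closed points. Thus $\int_R y=\chi(R)\rk(y)$ for all $y\in\MM(R)$.

By resolution of singularities, there are a smooth projective variety $\wt V$ and morphisms $f:\wt V\to V$ and $g:\wt V\to R$, with $f$ generically finite of degree prime to $p$ over each component. Then $u=f_*1$ is invertible. For $\gamma\in\MM(V)$, set $y=g_*f^*(\gamma u^{-1})$. The projection formula gives
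$$
\int_V\gamma=\int_R y=\chi(R)\rk(y),
$$
which proves (1). For (2), let $r\in R(k')$. The homomorphism $r^*:\MM(R)\to\F_p$ kills nilpotents, so it equals $\rk$. Therefore
$$
\rk(y)=\int_{R_{k'}}y\cdot r_*1=\int_{V_{k'}}\gamma\, u^{-1}f_*g^*r_*1 .
$$
Take $\alpha=\chi(R)\,u^{-1}f_*g^*r_*1$. It is nilpotent because $f_*g^*r_*1$ comes from $\Omega^b(V_{k'})$.
\end{proof}

\subsection{Restriction to function fields}
Apart from the norm residue theorem, the one deep input is the following.

\begin{theorem}
\label{thm:norm}
Let $i\geq2$ and let $s\in H^i(k,\Z/p)$ be a nonzero symbol. There is a smooth projective geometrically connected $k$-variety $R_s$ of dimension $p^{i-1}-1$ with the following properties.
\begin{enumerate}
\item For any $L/k$, one has $s_L=0$ if and only if $(R_s)_L$ has a closed point of degree prime to $p$.
\item The kernel of $H^i(k,\Z/p)\to H^i(k(R_s),\Z/p)$ is generated by $s$.
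\end{enumerate}
\end{theorem}

These are Rost's norm varieties \cite[Thm.~1.21]{SJ}. Property (2) is \cite[Thm.~2.1]{OVV} for $p=2$. For general $p$, see \cite[Thm.~2.1]{MS} or \cite[Thm.~0.1]{WZ}.

\begin{prop}
\label{prop:kernel}
Let $V$ be a smooth projective $k$-variety such that $\int_V$ is not identically zero on $\MM(V)$. Let $L$ range over all field extensions of $k$.
\begin{enumerate}
\item For $2\leq i\leq j$, one has $N^i(V_L)=0$.
\item The groups $N^{j+1}(V_L)$ are finite, of order bounded independently of $L$.
\item Suppose that $V\subset\P^N_k$ is a complete intersection with a smooth linear section $V'$ such that $\chi(V')\neq0$ and $2\dim V'<\dim V$. Then $N^{j+1}(V_L)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The variety $V$, a class with nonzero integral, and $V'$ in case (3), are defined over a finitely generated subfield of $k$ containing $\mu_p$. We replace $k$ by this subfield and fix an embedding $k\subset\C$. Let $2\leq i\leq j+1$, and let $S\subset N^i(V_L)$ be a finite-dimensional subspace. We must bound $\dim S$. Galois cohomology commutes with filtered unions of fields, so we may suppose $L$ finitely generated over $k$.

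By the norm residue theorem, $S$ lies in the span of finitely many symbols $s_0,\dots,s_{r-1}$. Put $L_0=L$. Define $L_{a+1}$ to be $L_a$ if $s_a$ vanishes over $L_a$, and to be the function field of the norm variety $R_a$ of $(s_a)_{L_a}$ otherwise. Embed $L_r$ in $\C$ over $k$.

The space $S$ dies over $L_r$. By Theorem~\ref{thm:norm}(2), the dimension of its image drops by at most one at each step. Call $a$ \textsl{critical} if it drops between $L_a$ and $L_{a+1}$. There are exactly $\dim S$ critical indices. If $a$ is critical, then $(s_a)_{L_a}$ is a nonzero element of the image of $S$, so it lies in $N^i(V_{L_a})$. By Theorem~\ref{thm:norm}(1), Lemma~\ref{lem:degree} then applies to $R_a$ and $V_{L_a}$.

If $i\leq j$, then $\dim R_a<b$, and Lemma~\ref{lem:degree}(1) shows that there is no critical index. This proves (1).

Now let $i=j+1$, and consider the ring
$$
T=MU^{2*}(V(\C))\otimes_{\mathbb L}\F_p .
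$$
It is finite, since the complex cobordism of a finite complex is a finitely generated $\mathbb L$-module \cite[Lecture~5]{adams}, and it does not depend on $L$. Topological realization gives ring homomorphisms $\MM(V_{L_a})\to T$, compatible with integration. Their images form a chain of subrings $T_0\subset T_1\subset\dots\subset T_r$. For $a$ critical, Lemma~\ref{lem:degree}(2) provides a nilpotent $\alpha\in T_{a+1}$ with
\begin{equation}
\label{eq:alpha}
\int_V\gamma\,(1-\alpha)=0\qquad\text{for all }\gamma\in T_a.
\end{equation}
If $\alpha$ were in $T_a$, then $1-\alpha$ would be invertible in $T_a$, and $\int_V$ would vanish on $T_a$, against our hypothesis. So $T_a\neq T_{a+1}$, and $\dim S\leq\dim_{\F_p}T$. This proves (2).

For (3), let $D=\dim V'$ and let $\iota:V'(\C)\to V(\C)$ be the inclusion. By the Lefschetz theorem, $V(\C)\to\C\P^\infty$ is $(\dim V)$-connected. So $\C\P^D\subset\C\P^\infty$ lifts, up to homotopy, to a map $\rho:\C\P^D\to V(\C)$. By cellular approximation, $V'(\C)\to\C\P^\infty$ is homotopic to a map $\mu:V'(\C)\to\C\P^D$. As $2D<\dim V$, the maps $\iota$ and $\rho\mu$ are homotopic. Hence $\iota^*T$ consists of polynomials in $h$. If a critical index existed, we could thus choose a polynomial $g$ with $g(h)\,\iota^*(1-\alpha)=1$. Taking $\gamma=\iota_*g(h)$ in \eqref{eq:alpha} would give $\chi(V')=0$. Therefore $S=0$.
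\end{proof}

\section{Chains of lines on complete intersections}
\label{sec:chains}

Let $X\subset\P^N$ be a smooth complex complete intersection, defined by forms $f_1,\dots,f_c$ of degrees $d_a\geq2$. For a prime $p$ with valuation $v_p$, and for $j\geq1$, set
$$
w=\sum_{a=1}^c(2d_a-1),\qquad
w(p,j)=\sum_{a=1}^c\Bigl(p^{\,jv_p(d_a)}+2\sum_{r=1}^{d_a-1}p^{\,jv_p(r)}\Bigr)\geq w .
$$
We assume that $N\geq w$. In particular, $X$ is Fano of dimension at least $2$.

For $x\in X$, expand $f_a(tx+z)=\sum_{r=1}^{d_a}t^{d_a-r}f_{a,r}^x(z)$, where $f^x_{a,r}$ is a form of degree $r$ in $z$ and $f^x_{a,d_a}=f_a$. For $x,y\in X$, let $Z_{x,y}\subset\P^N$ be defined by the $w$ equations
$$
f_a=f_{a,r}^x=f_{a,r}^y=0\qquad(1\leq a\leq c,\quad 1\leq r<d_a).
$$
A point of $Z_{x,y}$ is joined to both $x$ and $y$ by lines in $X$, or coincides with one of them and is joined to the other. So $x$ and $y$ are rationally equivalent over any field where $Z_{x,y}$ has a point.

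\begin{lemma}
\label{lem:smooth}
For $(x,y)$ in a dense open subset of $X\times X$, the scheme $Z_{x,y}$ is a smooth complete intersection of dimension $N-w$.
\end{lemma}
\begin{proof}
Let $C$ be the scheme of pairs $(x,z)$ of distinct points that span a free line in $X$. Both projections $C\to X$ are smooth of relative dimension $N-\sum d_a$, and every line of $X$ through a general point is free, see \cite[II.3]{kollar}. For general $(x,y)$, the line $xy$ is not in $X$, so $Z_{x,y}$ contains neither $x$ nor $y$. It is then the scheme-theoretic fiber over $(x,y)$ of $C\times_XC\to X\times X$, where the fiber product is taken along $z$. By generic smoothness, this fiber is empty or smooth of dimension $2(N-\sum d_a)-\dim X=N-w$. It is not empty, because $w\leq N$.
\end{proof}

\begin{prop}
\label{prop:chains}
Suppose that $N\geq w(p,j)$. For general $x_0\in X(\C)$, the $\C(X)$-scheme $V=Z_{\eta,x_0}$ is a smooth complete intersection of dimension $N-w$. A general linear section $V'\subset V$ of dimension $w(p,j)-w$ has nonzero Morava genus of height $j$ at $p$.
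\end{prop}
\begin{proof}
The first claim follows from Lemma~\ref{lem:smooth}. In $\MM(\P^N)$, the class $c_1(\OO(r))=[r](h)$ is a unit times $h^{p^{jv_p(r)}}$. So $[V]=u\,h^{w(p,j)}$ for a unit $u$, and
$$
\chi(V')=\int_{\P^N}[V]\,h^{N-w(p,j)}=\int_{\P^N}u\,h^N=\rk(u)\neq0. \qedhere
$$
\end{proof}

\section{Cubic hypersurfaces and Weil restrictions of quadrics}
\label{sec:cubics}

In this section $p=2$, $j\geq2$, and $m=2^j$, so that $b=m-1\geq3$. The ground field $k$ contains $\C$ and carries an anisotropic $j$-fold Pfister form $\varphi$. Our goal is the following statement.

\begin{prop}
\label{prop:cubic}
Let $X\subset\P^{n+1}_k$ be a smooth cubic hypersurface with $n\geq m$, let $x\in X(k)$, and let $o\in\CH_0(X)$ be the class cut out by a line. There is a smooth projective connected $k$-variety $V$ with $\chi(V)\neq0$ and $x-o\in2\,\CH_0(X_{k(V)})$.
\end{prop}

Projection from $x$ presents $X$ birationally as a double cover of projective space. The lines with triple contact at a varying point of $X$ form a quadric bundle. We will take its Weil restriction along the double cover, and compute a characteristic number by comparison with a constant quadric bundle.

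\subsection{Integration over open sets}

\begin{defin}
A $k$-scheme $Z$ is \textsl{negligible} if $\chi(V)=0$ for every smooth projective connected $k$-variety $V$ with $Z(k(V))\neq\emptyset$.
\end{defin}

Let $U\subset\P^r_k$ be an open subset with negligible complement. By the localization sequence, $\int_{\P^r}$ factors through a map $\int_U:\MM(U)\to\F_2$. For $A$ projective over $U$, we also write $\int_U$ for its composition with the push-forward $\MM(A)\to\MM(U)$.

\begin{lemma}
\label{lem:open}
Two classes in $\MM(A)$ that agree outside a negligible closed subset $Z\subset A$ have the same image under $\int_U$.
\end{lemma}
\begin{proof}
Their difference is a combination of classes $[Y\to Z]$, with $Y$ smooth, connected, and projective over $U$. Extend $Y\to U$ to a morphism $\overline Y\to\P^r$, where $\overline Y$ is a smooth projective compactification of $Y$. Then $\int_U[Y]=\chi(\overline Y)$, which is zero since $Z$ is negligible.
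\end{proof}

\subsection{The constant quadric}
Choose a subform $q\subset\varphi$ of dimension $m/2+1$. It becomes isotropic over exactly the fields that make $\varphi$ hyperbolic. Its quadric $Q$ has dimension $m/2-1<b$, so $Q$ is negligible by Springer's theorem and Lemma~\ref{lem:degree}(1). For an \'etale double cover $\wt U\to U$, the Weil restriction
$$
B_U=\mathrm{R}_{\wt U/U}(Q\times\wt U)=(Q\times Q\times\wt U)/(\Z/2)
$$
is smooth and projective over $U$, of relative dimension $m-2$.

\begin{lemma}
\label{lem:constant}
Let $\Phi$ be a quartic form on $\P^m_k$ with negligible zero locus. Let $U$ be the complement of that locus, and let $\wt U\to U$ be the cover $\omega^2=\Phi$, with $\omega\in\OO(2)$. Then $\int_U[B_U]=1$.
\end{lemma}
\begin{proof}
We first show that $[B_U]$ is given by a universal formula. Fix a large integer $M$. Let $\wt E=\A^{M+1}\bslash0$ and $E=\wt E/\{\pm1\}$. Then $E$ is the complement of the zero section in $\OO_{\P^M}(-2)$. By homotopy invariance and localization, $\MM(E)$ is generated by $h$. So $[B_E]=\sum a_rh^r$ for some $a_r\in\F_2$.

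Consider any \'etale double cover $\omega^2=\Psi$ of a smooth variety $Y$ over an extension of $k$, where $\omega$ lies in a line bundle $\LL$ generated by sections $g_0,\dots,g_M$. The functions $g_r/\omega$ exhibit this cover as the pull-back of $\wt E\to E$ along a morphism $Y\to E$, under which $h$ pulls back to $c_1(\LL)$. Hence
\begin{equation}
\label{eq:universal}
[B_Y]=\sum_r a_r\,c_1(\LL)^r\quad\text{in }\MM(Y).
\end{equation}
On $\P^m$ we have $c_1(\OO(2))=h^m$, and $\chi(\P^m)=0$ by \eqref{eq:sparse}. Thus $\int_U[B_U]=a_1$.

To find $a_1$, we apply \eqref{eq:universal} to a second cover. Over $k'=k(t)$, take $\LL=\OO_{\P^1}(1)$ and $\Psi=u^2-tv^2$, and let $Y=\{\Psi\neq0\}\subset\P^1_{k'}$. The complement of $Y$ is a point of degree $2$, which is negligible by Lemma~\ref{lem:degree}(1). Let $\overline B\to\P^1$ be a smooth projective compactification of $B_Y$. It is connected of dimension $m-1=b$, and
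$$
\chi(\overline B)=\int_Y[B_Y]=a_0\chi(\P^1)+a_1=a_1.
$$

Write $\varphi=\langle1\rangle\perp\varphi'$, and let $R\subset\P^m_{k'}$ be the quadric $\varphi'(y)=u^2-tv^2$. As $-1$ is a square, $R$ is defined by the anisotropic form $\varphi\perp\langle t\rangle$. Its genus is $\chi(R)=\int_{\P^m}h^m=1$. We claim that there are rational maps in both directions between $R$ and $\overline B$.

Over $k'(R)$, the form $\varphi'$ represents $\delta=u^2-tv^2\neq0$. So $\varphi$ becomes isotropic, hence hyperbolic, after adjoining $\sqrt\delta$. Then $q$ becomes isotropic, and $B_Y$ has a $k'(R)$-point. Conversely, over $k'(\overline B)$, the form $\varphi$ becomes hyperbolic after adjoining $\sqrt\delta$. So it is hyperbolic or a Pfister multiple of $\langle1,-\delta\rangle$. Since $\langle1,-\delta\rangle$ represents $t$, so does $\varphi$, and $R$ has a $k'(\overline B)$-point. This proves the claim.

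By the Lang--Nishimura lemma and Springer's theorem, the map $\overline B\dashrightarrow R$ shows that $\overline B$ has no closed point of odd degree. If $\chi(\overline B)$ were zero, then Lemma~\ref{lem:degree}(1), applied to $R\dashrightarrow\overline B$, would give $\chi(R)=0$. Hence $a_1=\chi(\overline B)=1$.
\end{proof}

\subsection{Lines with triple contact}

\begin{proof}[Proof of Proposition~\ref{prop:cubic}]
Say that a field $L/k$ \textsl{trivializes} $x$ if $x-o\in2\,\CH_0(X_L)$. Suppose that the proposition is false. Then any $k$-scheme all of whose residue fields trivialize $x$ is negligible. We will compute one integral in two ways, obtaining $0$ and $1$.

\smallskip
\textit{Step 1: the double cover.}
Choose a linear subspace $\P^{m+1}\subset\P^{n+1}$ through $x$, with coordinates $(\lambda:y_0:\dots:y_m)$ in which $x=(1:0:\dots:0)$. On it, the equation of $X$ reads
$$
f=\lambda^2f_1(y)+\lambda f_2(y)+f_3(y),\qquad\deg f_r=r.
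$$
A point $y\in\P^m(L)$ determines the line $\{(\lambda:sy)\}$ through $x$, on which $f$ restricts to
\begin{equation}
\label{eq:residual}
s\,\bigl(\lambda^2f_1(y)+\lambda sf_2(y)+s^2f_3(y)\bigr).
\end{equation}
Put $\Phi=f_2^2-4f_1f_3$. If $\Phi(y)=0$, then either the line lies in $X$ and $o=3x$, or $o=x+2z$ for some $z\in X(L)$. In both cases $L$ trivializes $x$. So $\{\Phi=0\}$ is negligible, and $\int_U$ is defined on its complement $U\subset\P^m$.

Over $U$, the zeros of the quadratic factor in \eqref{eq:residual} form an \'etale double cover $\wt U$, isomorphic to the cover $\omega^2=\Phi$. It comes with a morphism $\wt U\to X\cap\P^{m+1}$.

\smallskip
\textit{Step 2: the Weil restriction.}
Let $P\to\wt U$ be the $\P^m$-bundle of lines $\ell\subset\P^{m+1}$ through the point $z\in X$ given by this morphism. On $P$, let $H$ be the pull-back of $\OO(1)$ by $z$, and let $G$ be the pull-back of the Pl\"ucker line bundle by $\ell$. The bundle of cubic forms on $\ell$, filtered by the order of vanishing at $z$, has graded pieces
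$$
H^3,\qquad GH,\qquad G^2H^{-1},\qquad G^3H^{-3}.
$$
Let $\JJ$ be the rank $2$ subquotient with graded pieces $GH$ and $G^2H^{-1}$. Since $f(z)=0$, the form $f$ defines a section $\sigma$ of $\JJ$. It vanishes where $f|_\ell$ has a zero of order at least $3$ at $z$, and then $3z=o$ in $\CH_0$.

Let $A=\mathrm R_{\wt U/U}(P)$, which is smooth and projective over $U$. For a vector bundle $\EE$ on $P$, let $\EE^\natural$ be the bundle on $A$ obtained by pulling back along the universal map $A\times_U\wt U\to P$ and pushing forward to $A$. This functor is exact and doubles ranks. A section $\tau$ of $\EE$ gives a section $\tau^\natural$ of $\EE^\natural$, whose zero scheme is the Weil restriction of that of $\tau$.

Consider a zero of $\sigma^\natural$ over a field $L$, and let $\Spec L'$ be the corresponding fiber of $\wt U$. Then $3z=o$ in $\CH_0(X_{L'})$. Pushing forward to $X_L$ and using \eqref{eq:residual}, we get $3(o-x)=2o$. So $L$ trivializes $x$, and the zero scheme of $\sigma^\natural$ is negligible. Set
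$$
\EE_1=\JJ\oplus G^{\oplus(m/2-1)}.
$$
The bundle $\EE_1^\natural$ has a section that vanishes only on a negligible closed subset. By Lemma~\ref{lem:open},
\begin{equation}
\label{eq:zero}
\int_Ue(\EE_1^\natural)=0.
\end{equation}

\smallskip
\textit{Step 3: a change of bundle.}
For a large integer $\nu$, set
$$
\EE_2=GH\oplus G^2H^{2^\nu-1}\oplus G^{\oplus(m/2-1)}.
$$
In the Grothendieck group $K_0(P)$, we have $[\EE_2]-[\EE_1]=[G^2H^{-1}]\,([H]^{2^\nu}-1)$. Fix $r$ with $2^r>\dim A$. As $[H]-1$ is nilpotent, the binomial theorem shows that this difference is divisible by $2^r$ once $\nu$ is large. So $[\EE_2^\natural]-[\EE_1^\natural]=2^r\theta$ for some $\theta\in K_0(A)$. The ring $\MM(A)$ has characteristic $2$, so the Chern polynomial of $2^r\theta$ is $1+\sum_{l\geq1}c_l(\theta)^{2^r}T^{2^rl}=1$. Hence
\begin{equation}
\label{eq:same}
e(\EE_2^\natural)=e(\EE_1^\natural).
\end{equation}

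\smallskip
\textit{Step 4: comparison with the constant quadric.}
The coordinate $\lambda$ is a section of $H$, and the Pl\"ucker coordinates $Y_l=\lambda\wedge y_l$, for $0\leq l\leq m$, are sections of $G$. Where $\lambda(z)\neq0$, the $Y_l$ are the coordinates of the point $\ell\cap\{\lambda=0\}$, and they identify $P$ with the trivial $\P^m$-bundle. On that locus, the section
$$
\tau=\bigl(\lambda Y_m,\ \lambda^{2^\nu-1}q(Y_0,\dots,Y_{m/2}),\ Y_{m/2+1},\dots,Y_{m-1}\bigr)
$$
of $\EE_2$ is transverse and cuts out the constant quadric $Q$.

Let $Z\subset A$ be the zero scheme of $\tau^\natural$, and let $U_0=\{f_3\neq0\}\subset U$. Over $U_0$, both points of each fiber of $\wt U$ have $\lambda\neq0$. So $\tau^\natural$ is transverse over $U_0$, and $Z|_{U_0}\cong B_U|_{U_0}$.

Let $Z_\infty$ and $B_\infty$ be the parts of $Z$ and $B_U$ lying over $U\bslash U_0$. Over a point of $U\bslash U_0$, the fiber of $\wt U$ consists of two distinct rational points, exactly one of which has $\lambda=0$. Looking at the other one, we see that $Q$ has a point over every residue field of $Z_\infty$ or $B_\infty$. Since $Q$ is negligible, so are $Z_\infty$ and $B_\infty$.

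Let $B'$ be a resolution of the closure of $B_U|_{U_0}$ in $A\times_UB_U$, chosen to be an isomorphism over $U_0$. The class $[B'\to A]$ agrees with $e(\EE_2^\natural)$ outside $Z_\infty$, and the class $[B'\to B_U]$ agrees with $1$ outside $B_\infty$. Lemmas~\ref{lem:open} and~\ref{lem:constant} now give
$$
\int_Ue(\EE_2^\natural)=\int_U[B']=\int_U[B_U]=1.
$$
This contradicts \eqref{eq:zero} and \eqref{eq:same}.
\end{proof}

\begin{remark}
The hypothesis $n\geq2^j$ enters through the class $c_1(\OO(2))=h^{2^j}$ of the double cover, which is zero on projective spaces of smaller dimension. Degree $4$ on a cubic fourfold would require $j=3$, and this is why the argument does not apply there.
\end{remark}

\section{Proofs of the main results}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Choose $x_0$ on a line contained in $X$, so that $o=3x_0$. By Lemma~\ref{lem:torsion}, we have $\Hred^r(X_F,\Q/\Z)=\Hred^r(X_F,\Z/2)$ for all $r\geq1$.

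Put $j=i-1$ and $k=\C(X)(t_1,\dots,t_j)$. The Pfister form $\langle\!\langle t_1,\dots,t_j\rangle\!\rangle$ is anisotropic over $k$. Proposition~\ref{prop:cubic}, applied to $X_k$ and $x=\eta$, yields a smooth projective $k$-variety $V$ with $\chi(V)\neq0$ and $\eta-x_0\in2\,\CH_0(X_{k(V)})$. By Lemma~\ref{lem:embed}, the group $\Hred^r(X_F,\Z/2)$ embeds in $N^r(V_{k_F})$.

For $r=i$, Proposition~\ref{prop:kernel}(2) bounds its order independently of $F$. This gives the finiteness, and Lemma~\ref{lem:rigid} gives the isomorphism. For $2\leq r<i$, the group is zero by Proposition~\ref{prop:kernel}(1). In degrees $0$ and $1$, universal triviality holds because $X$ is connected and simply connected.
\end{proof}

\begin{cor}
Let $X$ and $i$ be as in Theorem~\ref{thm:cubic}. For every smooth projective connected complex variety $Y$,
$$
\Hur^i(X\times Y/\C,\Q/\Z)=\Hur^i(X/\C,\Q/\Z)\oplus\Hur^i(Y/\C,\Q/\Z).
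$$
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:cubic} with $F=\C(Y)$. The component in $H^i(F,\Q/\Z)$ of an unramified class on $X\times Y$ is its restriction to $\{x_0\}\times Y$, which is unramified.
\end{proof}

For complete intersections we prove a more precise statement, in the notation of \S\ref{sec:chains}.

\begin{theorem}
\label{thm:ci_text}
Let $X\subset\P^N$ be a smooth complex complete intersection of multidegree $(d_1,\dots,d_c)$, with all $d_a\geq2$. Let $i\geq2$ and let $p$ be a prime.
\begin{enumerate}
\item If $N\geq w(p,i-1)$, then $\Hur^i(X/\C,\Z/p)$ is finite, and for every $F/\C$,
$$
\Hur^i(X_F/F,\Z/p)=H^i(F,\Z/p)\oplus\Hur^i(X/\C,\Z/p).
$$
\item If $N>2w(p,i-1)-w$, then $\Hur^i(X/\C,\Z/p)$ is universally trivial.
\end{enumerate}
\end{theorem}
\begin{proof}
In both cases $N\geq w(p,i-1)$. Take $x_0$, $V$, and $V'$ from Proposition~\ref{prop:chains}, with $j=i-1$ and $k=\C(X)$. The points $\eta$ and $x_0$ are rationally equivalent over every residue field of $V$. So $\Hred^i(X_F,\Z/p)$ embeds in $N^i(V_{F(X)})$ by Lemma~\ref{lem:embed}. Moreover, $\int_V[V']=\chi(V')\neq0$. Part (1) now follows from Proposition~\ref{prop:kernel}(2) and Lemma~\ref{lem:rigid}. The inequality in (2) says that $2\dim V'<\dim V$, so part (2) follows from Proposition~\ref{prop:kernel}(3).
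\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Let $j=i-1\geq2$. For every prime $p$ and every $d\geq1$,
$$
\sum_{r=1}^{d}p^{\,jv_p(r)}\leq\sum_{p^s\leq d}\frac{d}{p^s}\,p^{js}=d\sum_{p^s\leq d}p^{(j-1)s}\leq2d^{\,j}.
$$
Hence $w(p,j)\leq4\sum_ad_a^{\,j}$, and the hypothesis of Theorem~\ref{thm:ci_text}(2) holds at every prime. By Lemma~\ref{lem:torsion}, the torsion group $\Hred^i(X_F,\Q/\Z)$ has no element of prime order, so it is zero.
\end{proof}

\begin{remark}
For a quartic hypersurface, $w=7$, $w(2,3)=84$, $w(3,3)=59$, and $w(p,3)=7$ for $p\geq5$. So $\Hur^4(X/\C,\Q/\Z(3))$ is universally trivial for every smooth quartic of dimension at least $161$. We do not claim that these bounds are optimal. For $i=3$ they are weaker than those of \cite{CT:descente}.
\end{remark}

\end{document}
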